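# FAMILIES OF CURVES OVER A VERY GENERAL RIEMANN SURFACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider non-isotrivial families of smooth curves over a very general pointed curve of genus $b$. Landesman and Litt showed that the fibres have genus at least $\sqrt{b+1}$, and asked whether this genus must grow linearly with $b$. We prove that it is at least $\exp(c\sqrt b/\log b)$. If some fibre degenerates and $b\ge 9$, the family comes from the construction of Kodaira and Parshin, and the genus is at least exponential in $b$. One step in the proof is that every cover of a surface, of degree not too large, has a simple closed curve with a closed lift.

## 1. Introduction

Kodaira [Ko] and Parshin [Pa] produced non-isotrivial families of curves by taking branched covers of a fixed curve and letting a branch point move. Their construction gives a family over any curve from which a point has been removed, but the fibres have very large genus. Landesman and Litt [L-L] proved that over a very general curve some growth is unavoidable. In this paper we show that the growth is faster than any polynomial.

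We first fix notation. Let $B$ be a compact Riemann surface of genus $b\ge2$, let $Z\subset B$ be a set of $s\geq 0$ points, and put $B^\circ=B\setminus Z$. We call $(B,Z)$ *very general* if it lies in no proper subvariety of $\mathcal M_{b,s}$ defined over $\overline{\mathbb Q}$. A *family* is a smooth projective morphism $X\to B^\circ$ whose fibres are connected curves of genus $g\ge2$.

For a non-isotrivial family over a very general $(B,Z)$, the bound of [L-L, Corollary 1.2.8] is
$$g\ge\sqrt{b+1}.\tag{1.1}$$
It is asked there whether $g$ must grow linearly with $b$, and the question was recently recalled by Farkas [Fa]. The answer is yes, and much more is true.

**Theorem 1.2.** *There is an absolute constant $c>0$ such that every non-isotrivial family over a very general $(B,Z)$ satisfies*
$$g\ \ge\ \exp\bigl(c\sqrt b/\log b\bigr).$$

We say that a family *degenerates* if the moduli map $B\to\overline{\mathcal M}_g$ meets the boundary. We say that it is of *Kodaira–Parshin type* if there is a finite map $X\to B^\circ\times B$ over $B^\circ$ which is unramified away from the diagonal and from $B^\circ\times Z$.

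**Theorem 1.3.** *Let $b\ge9$. A family over a very general $(B,Z)$ which degenerates is of Kodaira–Parshin type, and $g-1\ge(b-1)2^{b/4}$.*

There are degenerating families with $g=(2b-1)4^b+1$, so exponential growth is the true behavior in Theorem 1.3. For families which do not degenerate we do not close the gap between $\sqrt b/\log b$ and $b$ in the exponent. The loss occurs only in the following topological result.

**Theorem 1.4.** *There is an absolute constant $c>0$ with the following property. Given an oriented surface of genus $b\geq 2$, possibly with punctures or boundary, and an unramified cover of degree at most $\exp(c\sqrt b/\log b)$, some nonseparating simple closed curve has a closed lift of degree one.*

For regular covers this is a lower bound in a problem of Livingston [Li], who asked for the smallest finite quotient of a surface group with no simple loop in its kernel. A pigeonhole argument on handles, as in [D-T], gives only a polynomial bound.

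The plan of the proof is as follows. Since $(B,Z)$ is very general, the family deforms with it. This gives a holomorphic map from a finite cover of $\mathcal M_{b,s+1}$ to $\mathcal M_g$. In §3 we extend this map to the compactifications and compare the normal bundles of the boundary strata.

There are then two cases. If the map reaches the boundary of $\overline{\mathcal M}_g$, we show in §4 that the vanishing curves embed the homology of $B$ in that of the fibre, and from this we recover a branched covering. Such coverings are estimated directly in §2. If the map does not reach the boundary, we show in §5 that the monodromy is finite, of order $O(g)$, on all but three handles of $B$. Theorem 1.4 then gives the bound.

Maps defined on the moduli spaces themselves, with target of genus at most $3\cdot2^{b-3}$, were classified in [A-A-S] and [DP-S]. As in those papers, we use rigidity of holomorphic families and the images of Dehn twists. Their theorems do not apply here, since we have no control over the finite cover. Other borrowed ideas are credited where they occur.

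## 2. Kodaira–Parshin families

The purpose of this section is to show that for families of Kodaira–Parshin type the least fibre genus is exponential in $b$. Here $(B,Z)$ need not be general.

We begin with an example. Let $Z=\{z\}$, and let $q:\tilde B\to B$ be the unramified cover with group $H_1(B,\mathbb Z/2)$. Since $q^*$ kills the 2-torsion of $\mathrm{Pic}^0(B)$, there is a homomorphism $r:\mathrm{Pic}^0(B)\to\mathrm{Pic}^0(\tilde B)$ with $r(L)^2=q^*L$. For $x\ne z$, the line bundle $r(\mathcal O(x-z))\otimes q^*\mathcal O(z)$ defines a double cover of $\tilde B$ branched along $q^{-1}(x+z)$. These covers form a family over $B^\circ$ because $\mathrm{Pic}(B^\circ)$ is divisible. They have genus $(2b-1)4^b+1$ and acquire nodes as $x\to z$.

**Proposition 2.1.** *A non-isotrivial family of Kodaira–Parshin type satisfies $g-1\ge(b-1)2^{b/4}$.*

*Proof.* Let $d$ be the degree of $X\to B^\circ\times B$. By Riemann–Hurwitz it suffices to prove that $d\ge2^{b/4}$. The fundamental group of $\{(x,y)\in B^\circ\times B^\circ:x\ne y\}$ acts on the $d$ sheets. A small loop around the diagonal acts by a permutation $m$, and $m\ne1$ since the family is not isotrivial. The loops in which only $y$ moves act transitively, since the fibres are connected.

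We first look for a subsurface $S$ of small genus with connected boundary, containing $y$ and $Z$ but not $x$, whose $y$-loops already act transitively. We use the random subproducts of [B-C-F-L-S]. Start with a disc, and suppose the $y$-loops in $S$ have $N>1$ orbits. Choose standard generators $u_1,\dots,u_{2l}$ for the handles outside $S$, oriented so that all products
$$w=u_1^{e_1}\cdots u_{2l}^{e_{2l}},\qquad e_i\in\{0,1\},$$
are simple loops.

Given an orbit $O$, let $u_i$ be the first generator which does not preserve it. For fixed values of the other exponents, at most one value of $e_i$ makes $w$ preserve $O$. Hence some $w$ fails to preserve at least half of the orbits. Adding to $S$ one handle containing $w$ leaves at most $3N/4$ orbits. We thus obtain $S$ of genus $j\le\log_{4/3}d$.

Now choose subsurfaces $x\in R_0\subset R_1\subset\dots\subset R_{b-j}=B\setminus S$ with connected boundary, where $R_k$ has genus $k$. Let $G_k$ be the permutation group generated by the $x$-loops in $R_k$. It commutes with the $y$-loops in $B^\circ\setminus R_k$. In particular $G_{b-j}$ centralizes a transitive group, so its order is at most $d$.

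There are an $x$-loop $\alpha$ in $R_{k+1}$ and a $y$-loop $\beta$ in $B^\circ\setminus R_k$ which cross exactly once. The torus $\alpha\times\beta$ meets the diagonal transversally in one point, so $[\alpha,\beta]$ acts by a conjugate of $m^{\pm1}$. Hence $G_{k+1}\ne G_k$. It follows that $2^{b-j}\le d$, and so $b\le4\log_2d$. ∎

## 3. The classifying map

### *§3.1 Moving the base curve*

From now on $(B,Z)$ is very general and $X\to B^\circ$ is not isotrivial. Let $\Sigma$ be the surface underlying $B$, choose $x\in B^\circ$, and put $Z^+=Z\cup\{x\}$. Let $\mathcal T$ be the Teichmüller space of $(\Sigma,Z^+)$ and $\mathrm{Mod}$ its pure mapping class group. This group contains $\pi=\pi_1(B^\circ,x)$ as the point-pushing subgroup.

The fibres of the map on $\mathcal T$ which forgets $x$ will be called *Bers fibres*. One of them is the universal cover of $B^\circ$. Let $F$ be the surface underlying the fibre $X_x$, and let $\rho:\pi\to\mathrm{Mod}(F)$ be the monodromy.

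For a hyperbolic surface $Y$ of finite type, the Teichmüller space $\mathcal T(Y)$ is a bounded domain on which $\mathrm{Mod}(Y)$ acts with finite stabilizers. So a holomorphic family over an algebraic curve is isotrivial exactly when its monodromy is finite. We shall use the following rigidity theorem.

**Theorem 3.1** (Imayoshi–Shiga [I-S]). *Two nonconstant holomorphic maps from the universal cover of a smooth algebraic curve to $\mathcal T(Y)$ which are equivariant for the same monodromy homomorphism are equal.*

In particular, the centralizer of $\rho(\pi)$ fixes a point of $\mathcal T(F)$ and is finite.

**Proposition 3.2.** *The conjugacy class of $\rho$ has finite orbit under $\mathrm{Mod}$. The classifying map of $X$ extends to a holomorphic map $\phi:\mathcal T\to\mathcal T(F)$ which is equivariant for $\rho$. It is also equivariant for a homomorphism $\hat\rho:\Gamma\to\mathrm{Mod}(F)$, where $\Gamma\subset\mathrm{Mod}$ is a torsion-free normal subgroup of finite index. The resulting family over $\mathcal T/\Gamma$ is algebraic.*

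*Proof.* Spread $X$ out over a finitely generated field and take a slice. We obtain a connected variety étale over $\mathcal M_{b,s}$, and a family extending $X$ over the total space $U$ of its punctured universal curve. The image of $\pi_1(U)$ in $\mathrm{Mod}$ has finite index, which proves the first assertion.

The kernel of $\pi_1(U)\to\mathrm{Mod}$ meets the normal subgroup $\pi$ trivially, so it commutes with $\pi$. Its monodromy is therefore finite. Pass to a connected finite étale cover $U'\to U$ whose fundamental group has torsion-free images in $\mathrm{Mod}$ and $\mathrm{Mod}(F)$. The monodromy of $U'$ then factors through the image $\Gamma$ of $\pi_1(U')$ in $\mathrm{Mod}$, by a homomorphism $\hat\rho$.

We obtain a holomorphic map $U'\times_{\mathcal T/\Gamma}\mathcal T\to\mathcal T(F)$. Its source is a union of copies of Bers fibres. On two copies of the same Bers fibre the maps have the same monodromy on a subgroup of finite index in $\pi$, so they agree by Theorem 3.1. Thus the map descends to a map $\phi$ on the complement of a proper analytic subset of $\mathcal T$.

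Since $\phi$ is bounded, it extends to $\mathcal T$. The domain $\mathcal T(F)$ has a negative plurisubharmonic exhaustion function [Kr], so by the maximum principle the extension takes values in $\mathcal T(F)$. The induced map on $\mathcal T/\Gamma$ is holomorphic and rational, hence algebraic.

For $w\in\pi$, the maps $\phi\circ w$ and $\rho(w)\circ\phi$ agree on every Bers fibre, again by Theorem 3.1. Finally we replace $\Gamma$ by a subgroup of finite index which is normal in $\mathrm{Mod}$. ∎

The map $\phi$ determines $\hat\rho$ up to passage to a subgroup of finite index. The constructions below are unaffected by such a passage. They are therefore compatible with the action of the whole group $\pi$ through $\rho$.

### *§3.2 Boundary strata and their normal bundles*

Let $\mathcal C$ be a multicurve in $\Sigma\setminus Z^+$. Pinching $\mathcal C$ gives a boundary stratum $\mathcal T_{\mathcal C}=\prod_S\mathcal T(S)$. Here $S$ runs over the components of $\Sigma\setminus(Z^+\cup\mathcal C)$, regarded as punctured surfaces. Near a point of the stratum, let $q_c$ be the parameter which smooths the node $c\in\mathcal C$.

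A smooth curve over the complement of a normal crossing divisor extends to a stable curve if it does so at the generic points of the divisor [dJ-O]. By stable reduction, our family therefore extends after a substitution $q_c=u_c^N$. Let $\nu\subset F$ be the vanishing curve of a node of the central fibre. Its smoothing parameter $t_\nu$ has no zeros off $\prod u_c=0$, so
$$t_\nu=(\text{unit})\cdot\prod_{c\in\mathcal C}u_c^{Nm_\nu(c)},\qquad m_\nu(c)\in\mathbb Q_{\ge0}.\tag{3.3}$$

By the Picard–Lefschetz formula, $\hat\rho(T_c^N)=\prod_\nu T_\nu^{Nm_\nu(c)}$, where $T$ denotes a Dehn twist. Hence $m_\nu(c)$ depends only on the isotopy classes of $c$ and $\nu$. We put
$$V(c)=\{\nu:m_\nu(c)>0\},\qquad V(\mathcal C)=\bigcup_{c\in\mathcal C}V(c).$$
The components of $F\setminus V(\mathcal C)$ will be called the *pieces* for $\mathcal C$. For each piece $Y$, the stable limits give a holomorphic map $\phi_Y:\mathcal T_{\mathcal C}\to\mathcal T(Y)$. It is equivariant for a subgroup of finite index in the stabilizer of $\mathcal C$.

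Write $\psi_{c^\pm}$ and $\psi_{\nu^\pm}$ for the cotangent lines at the two branches of a node. For line bundles, written additively, $\equiv$ will mean that the same positive multiple of the two sides gives isomorphic holomorphic bundles, equivariantly for a subgroup of finite index. The conormal line of a boundary divisor is the product of the two cotangent lines. So (3.3) gives, on $\mathcal T_{\mathcal C}$,
$$\psi_{\nu^+}+\psi_{\nu^-}\equiv\sum_{c\in\mathcal C}m_\nu(c)\,(\psi_{c^+}+\psi_{c^-}).\tag{3.4}$$

**Definition 3.5.** A subsurface $S$ disjoint from $\mathcal C$ *moves* the piece $Y$ if the elements of $\Gamma$ which are supported in $S$ and preserve $Y$ have infinite image in the mapping class group of the punctured surface $Y$.

If $S$ does not move $Y$, then no subsurface of $S$ moves a piece contained in $Y$, for any multicurve for which this makes sense.

**Lemma 3.6.** *Let $S$ denote a component of the complement of $\mathcal C$.*

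(i) *Each piece is moved by at most one $S$.*

(ii) *If $S$ does not move $Y$, then $Y$ remains a piece when curves in $S$ are added to $\mathcal C$.*

(iii) *If $S$ has genus at least $2$ and is adjacent to $c\in\mathcal C$, and $\nu\in V(c)$, then $S$ moves a piece adjacent to $\nu$. In particular, for a given $\nu$ there are at most two such $S$.*

*Proof.* Pass to a subgroup of finite index which acts on $Y$ through a torsion-free group. The twists about $\mathcal C$ in this subgroup fix the image of $\phi_Y$, so they act trivially on $Y$. On each slice $\mathcal T(S)\times\{\mathrm{pt}\}$, the map $\phi_Y$ thus defines a family over a finite cover of the moduli space of $S$. Its monodromy does not depend on the slice.

Suppose $S$ moves $Y$. Apply Theorem 3.1 on algebraic curves which carry the fundamental group of this cover. We find that $\phi_Y$ is independent of the other factors. Mapping classes supported in the other components therefore fix a point of $\mathcal T(Y)$, which proves (i).

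For (ii), a power of the twist about a new curve $c$ acts trivially on $Y$. So no curve of $V(c)$ lies in the interior of $Y$.

For (iii), suppose $S$ moves neither piece. Then the left side of (3.4) is $\equiv0$ on $\mathcal T(S)$, while the right side is a nonzero combination of the $\psi$-classes of $S$. These classes are linearly independent in the rational cohomology of the configuration space of a fixed curve $E$ of genus at least $2$. Indeed, the kernel of restriction from $H^2(E^n)$ is spanned by the diagonals, whose $H^1\otimes H^1$ components are independent. The classes remain independent on finite covers, and this is a contradiction. ∎

### *§3.3 An obstruction along the diagonal*

By a *block* we mean a subsurface of genus $2$ with connected boundary and no marked points. The next lemma is a local form of Keel's proof that the relative dualizing sheaf of the universal curve is not semiample in characteristic zero [Ke, §3].

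**Lemma 3.7.** *Let $R$ be a component of the complement of $\mathcal C$ which has genus $2$ and exactly two punctures, and let $C\subset R$ be a block. Let $L$ be a sum of equivariant line bundles pulled back to $\mathcal T(R)$ from spaces $\mathcal T(Y)$, where $C$ moves none of the $Y$. If $L\equiv a_1\psi_1+a_2\psi_2$, then $a_1=a_2$.*

*Proof.* Fix a curve $E$ of genus $2$ and a tubular neighborhood $\mathcal N$ of the diagonal $\Delta\subset E\times E$. For a suitable marking, the monodromy of $\mathcal N\setminus\Delta\to\mathcal M_{2,2}$ is supported in $C$. So on a finite cover of $\mathcal N\setminus\Delta$ the maps to $\mathcal T(Y)$ are single valued. Line bundles on $\mathcal T(Y)$ are trivial, since it is Stein and contractible.

Let $K_i$ be the canonical bundle of the $i$-th factor. Taking a norm and rescaling $(a_1,a_2)$, we find that $a_1K_1+a_2K_2$ is holomorphically trivial on $\mathcal N\setminus\Delta$.

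Since $\Delta^2=-2$, the diagonal contracts to a normal surface singularity. By Levi's extension theorem, a trivializing section is meromorphic along $\Delta$. Comparing degrees on $\Delta$, we see that
$$a_1(K_1+\Delta)+a_2(K_2+\Delta)$$
is trivial on $\mathcal N$.

Let $I$ be the ideal of $\Delta$. The bundle $K_i+\Delta$ is trivial on $\Delta$, so its restriction to the first infinitesimal neighborhood is given by a class $\tau_i\in H^1(\Delta,I/I^2)\cong\mathbb C$. Exchanging the factors acts on $I/I^2$ by $-1$, so $\tau_2=-\tau_1$. Up to sign, $\tau_1-\tau_2$ is the Atiyah class of $K_E$, which is nonzero. The relation $a_1\tau_1+a_2\tau_2=0$ therefore gives $a_1=a_2$. ∎

Let $c$ be a curve and $C$ a block disjoint from it, joined by an arc to one side of $c$. Thickening their union on that side gives a subsurface $R(c,C)$ of genus $2$, bounded by $c$ and one other curve $y$. Lemma 3.7 and (3.4) imply

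**Corollary 3.8.** *Let $\nu\in V(c)$. If $C$ moves neither of the pieces for $\{c,y\}$ adjacent to $\nu$, then $\nu\in V(y)$.*

## 4. Maps which reach the boundary

Throughout this section we assume that $b\ge9$ and that $V(c)\ne\emptyset$ for some curve $c$. We shall show that $X$ is of Kodaira–Parshin type.

### *§4.1 Orienting the vanishing curves*

**Lemma 4.1.** *$V(c)\ne\emptyset$ for some nonseparating curve $c$.*

*Proof.* Suppose not. Let $c$ be separating and let $\nu\in V(c)$. We distinguish two cases.

*Case 1.* Both sides of $c$ have genus at least $2$. Let $S$ be a side of genus at least $5$. By Lemma 3.6, exactly one piece $Y$ adjacent to $\nu$ is moved by $S$. Cut $S$ along two nonseparating curves into two parts of genus at least $2$. The pieces do not change, so one of the parts contains a block $C$ which does not move $Y$.

Corollary 3.8 gives $\nu\in V(y)$. But the complement of $\{c,y\}$ has three components of genus at least $2$, contradicting Lemma 3.6 (iii).

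*Case 2.* One side of $c$ has genus at most $1$. Choose three disjoint blocks on the other side. By Case 1, cutting along their boundaries does not change the pieces. So one of these blocks moves neither piece adjacent to $\nu$. Corollary 3.8 gives $\nu\in V(y)$, which Case 1 has excluded. ∎

A *splitting* is a multicurve $\mathcal C$ whose complement has two components $R$ and $S$, both of genus at least $2$ and both adjacent to every curve of $\mathcal C$. By Lemma 3.6, each $\nu\in V(\mathcal C)$ has a piece moved by $R$ on one side and a piece moved by $S$ on the other.

If a splitting consists of two or three curves, then
$$V(c)\cap V(c')=\emptyset\quad\text{for distinct }c,c'\in\mathcal C.\tag{4.2}$$
Indeed, one side has genus at least $4$. Cut it into two parts of genus at least $2$, adjacent to $c$ and $c'$ respectively, and apply Lemma 3.6 (iii).

Now let $c$ be an oriented nonseparating curve. Call $R$ *admissible* if it is the component on the left of $c$ for some splitting containing $c$. Orient each $\nu\in V(c)$ so that the piece moved by $R$ is on its left.

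**Lemma 4.3.** *This orientation does not depend on the admissible subsurface $R$.*

*Proof.* Suppose first that $R'\subset R$, and let $S$ be the complement of $R$. Consider the piece at $\nu$ moved by $R'$ and the piece at $\nu$ moved by $S$. By Lemma 3.6 (ii), both are pieces for the union of the two splittings. By Lemma 3.6 (i), they are distinct. So $R'$ and $R$ give the same orientation.

It remains to show that any two admissible subsurfaces are joined by a chain of inclusions. Each contains one of the form $R=R(c,C)$, and the pure mapping class group $P$ of $\Sigma\setminus(Z^+\cup c)$ permutes these transitively. Fix one, with complement $S$. Let $t$ be a curve meeting each of $R$ and $S$ in a single nonseparating arc. Both $R$ and $T_tR$ lie in a regular neighborhood of $R\cup t$, which is admissible. So it suffices to show that the subgroup $P'$ generated by $T_t$ and the classes supported in $R$ or $S$ is all of $P$.

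If the puncture on the left of $c$ is filled in, $P'$ contains the standard twist generators [F-M, §4.4]. By the Birman exact sequence, we need only check that $P'$ contains all pushes of this puncture. The pushes in $P'$ form a $P'$-invariant subgroup of the fundamental group which contains the loops in $R$. Applying $T_t$ to a loop in $R$ which crosses $t$ once, we see that this subgroup contains a nonseparating simple loop of $S$. The images of that loop under mapping classes of $S$ generate $\pi_1(S)$. This proves the lemma. ∎

### *§4.2 A map on homology*

For an oriented nonseparating curve $c$ we may now define
$$\theta(c)=\sum_{\nu\in V(c)}[\nu]\ \in H_1(F,\mathbb Q).$$
Reversing $c$ changes the sign of $\theta(c)$. If $\mathcal C$ is a splitting by two or three curves, oriented as the boundary of $R$, then
$$\sum_{c\in\mathcal C}\theta(c)=0.\tag{4.4}$$
Indeed, by (4.2) the sum is the boundary of the union of the pieces moved by $R$.

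**Lemma 4.5.** *If $V(c)\ne\emptyset$, then $\theta(c)\ne0$.*

*Proof.* Choose a splitting $\{c,a\}$, with $R$ on the left of $c$ and $S$ on the right. Let $Y$ be a piece moved by $R$ and adjacent to some $\nu\in V(c)$. We claim that $Y$ is adjacent to a curve of $V(a)$.

Otherwise $Y$ is a piece for $\{c\}$, and a block $C\subset S$ does not move it. Join $C$ to the left side of $c$ and form $R(c,C)$, with second boundary curve $y$. For the splitting $\{c,y\}$, the piece on the left of $\nu$ lies in $Y$. By Lemma 4.3, the piece on the right is moved by the complement of $R(c,C)$. So $C$ moves neither piece, and Corollary 3.8 contradicts (4.2). This proves the claim.

In the same way, a piece moved by $S$ and adjacent to $V(a)$ is adjacent to $V(c)$. In the dual graph of $V(\{c,a\})$, direct the edges of $V(c)$ towards the pieces moved by $R$, and those of $V(a)$ away from them. Every vertex with an incoming edge has an outgoing edge, so there is a directed cycle. The corresponding loop in $F$ has nonzero intersection number with $\theta(c)$. ∎

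**Proposition 4.6.** *The function $\theta$ is induced by an injective equivariant linear map $H_1(\Sigma,\mathbb Q)\to H_1(F,\mathbb Q)$.*

*Proof.* Let $a,a'$ be disjoint nonseparating curves which are homologous in $\Sigma$. If they form a splitting, then $\theta(a)=\theta(a')$ by (4.4). Otherwise one side has genus at least $b-2$. That side contains a curve forming a splitting with each of $a$ and $a'$, and the same conclusion follows.

On a closed surface of genus at least $3$, any two homologous nonseparating curves are joined by a sequence of homologous curves in which consecutive terms are disjoint [Pu, Theorem 1.9]. An isotopy across a marked point is also such a step. Hence $\theta$ is a function on the primitive vectors of $H=H_1(\Sigma,\mathbb Z)$. By (4.4), $\theta(u+v)=\theta(u)+\theta(v)$ whenever $u,v$ form a basis of an isotropic direct summand.

For arbitrary $v\in H$, choose a hyperbolic pair $(e,e^*)$ orthogonal to $v$ and put
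$$\tilde\theta(v)=\theta(v+e)-\theta(e).$$
If $e'$ belongs to a second such pair, orthogonal to the first, then
$$\theta(v+e)+\theta(e')=\theta(v+e+e')=\theta(v+e')+\theta(e).$$
Any two pairs are orthogonal to a third, so $\tilde\theta$ is well defined. It agrees with $\theta$ on primitive vectors. Using $e$, $e'$ and $e+e'$ for $u$, $v$ and $u+v$, we see that
$$\epsilon(u,v)=\tilde\theta(u+v)-\tilde\theta(u)-\tilde\theta(v)$$
vanishes when $u\cdot v=0$.

Let $u',v'$ be orthogonal to $u,v$, with $u'\cdot v'=-u\cdot v$. Then $(u+u')\cdot(v+v')=0$. Expanding $\tilde\theta(u+u'+v+v')$ in two ways gives $\epsilon(u,v)=-\epsilon(u',v')$. Since $\epsilon$ is symmetric, this also holds when $u'\cdot v'=u\cdot v$. Three mutually orthogonal pairs now show that $\epsilon=0$.

Thus $\tilde\theta$ is linear, and it is equivariant by construction. It is nonzero by Lemmas 4.1 and 4.5. It is injective because $\Gamma$ acts irreducibly on $H_1(\Sigma,\mathbb Q)$. ∎

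### *§4.3 Recovering the covering*

By Poincaré duality we obtain an equivariant injection $A:H^1(\Sigma,\mathbb Q)\to H^1(F,\mathbb Q)$. By the theorem of the fixed part [De], the Hodge components of $A$ are flat over $\mathcal T/\Gamma$. A nonzero flat map is injective, since $H^1(\Sigma,\mathbb C)$ is irreducible. A map of type $(1,-1)$ or $(-1,1)$ has a kernel. So $A$ is a morphism of Hodge structures at every point.

By irreducibility and the Riemann bilinear relations, $A$ multiplies the intersection form by a constant $d>0$.

**Proposition 4.7.** *The family $X$ is of Kodaira–Parshin type.*

The proof is related to Kra's theorem on abelian Teichmüller discs [Kra], and to the use of equimeasurability by Markovic [Ma] and by Benirschke and Serván [B-S].

*Proof.* Work at a point of $\mathcal T$ representing $(B,Z^+)$, and put $Y=X_x$. For $\omega\in W=H^0(B,K_B)$ write $\tilde\omega=A\omega$. Let
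$$L:H^0(Y,K_Y^2)\longrightarrow H^0(B,K_B^2(Z^+))$$
be the transpose of $d\phi$. Since $A$ is flat, Rauch's variational formula gives $L(\tilde\omega^2)=d\cdot\omega^2$. The Teichmüller and Kobayashi metrics agree [Ro], so $L$ does not increase the $L^1$ norm.

For $\omega\ne0$, the functional $Q\mapsto\int_BL(Q)\,\bar\omega/\omega$ therefore has norm at most $1$. At $Q=\tilde\omega^2$ it takes the value $d\int_B|\omega|^2=\|\tilde\omega^2\|_1$. The $L^1$ norm is differentiable at $\tilde\omega^2$, so there is only one functional with these properties. Hence
$$\int_BL(Q)\,\frac{\bar\omega}{\omega}=\int_YQ\,\frac{\overline{\tilde\omega}}{\tilde\omega}\qquad\text{for all }Q\text{ and all }\omega\ne0.\tag{4.8}$$

Let $k:B\to\mathbb P(W^*)$ be the canonical embedding, and let $f:Y\to\mathbb P(W^*)$ be the map given by the forms $\tilde\omega$. Fix $Q$ and $\omega$, and regard the two integrands in (4.8) as finite complex measures $\mu$ and $\tilde\mu$.

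Let $\eta\in W$ be independent of $\omega$, and apply (4.8) to $\eta-\lambda\omega$ for all $\lambda\in\mathbb C$. The result says that the measures $(\eta/\omega)_*\mu$ and $(\tilde\eta/\tilde\omega)_*\tilde\mu$ on $\mathbb C$ have the same convolution with $\bar z/z$. Since $\bar\partial^2(\bar z/z)$ is a nonzero multiple of the Dirac measure, these two measures are equal. As $\eta$ varies, they determine the Fourier transforms of $k_*\mu$ and $f_*\tilde\mu$ on the affine chart $\omega\ne0$. Thus
$$k_*\mu=f_*\tilde\mu.\tag{4.9}$$

Take $Q=\tilde\omega^2$. Both measures are then positive, and comparing supports gives $f(Y)=k(B)$. So $f=k\circ p$ for a nonconstant map $p:Y\to B$. Moreover $\tilde\eta=h\,p^*\eta$ for a meromorphic function $h$ independent of $\eta$.

If $h_j$ are the local branches of $h$ over $B$, then (4.9) reads $\sum|h_j|^2=d$. Taking the Laplacian shows that $h$ is constant. For general $Q$, (4.9) now reads
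$$L(Q)=(\bar h/h)\,\mathrm{Tr}_p(Q).$$
In particular, $\mathrm{Tr}_p(Q)$ has no poles outside $Z^+$.

Suppose $p$ is ramified at a point $y$ over some $z\notin Z^+$. Let $D$ be the part of the ramification divisor over $z$. Since $\deg D\le2g-2b$, the bundle $K_Y^2(y-D)$ has degree at least $2g$. It therefore has a section $Q$ not vanishing at $y$. The trace of $Q$ has a simple pole at $z$, coming from $y$ alone. This is a contradiction, so $p$ is unramified outside $Z\cup\{x\}$.

Finally, $\pi$ acts trivially on $H^1(\Sigma)$, so the classes $\tilde\omega$ are invariant under $\rho(\pi)$. As $x$ varies, the maps $p$ therefore define a rational map from $X$ to $B$. It is a morphism because $b\ge2$. Together with the projection it gives the required map $X\to B^\circ\times B$. ∎

*Proof of Theorem 1.3.* If the family degenerates at $z\in Z$, then $V(c)\ne\emptyset$ for a curve $c$ enclosing $x$ and $z$. Apply Propositions 4.7 and 2.1. ∎

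## 5. Maps which do not reach the boundary

### *§5.1 A small subsurface which moves the fibre*

In this subsection we assume that $V(c)=\emptyset$ for all $c$. The only piece is then $F$ itself.

**Proposition 5.1.** *Let $b\ge9$. There is a subsurface $S$ of genus $2$ or $3$, with connected boundary and not containing $x$, which moves $F$.*

*Proof.* Suppose not. The same is then true for each of the maps $\phi\circ\sigma$ with $\sigma\in\mathrm{Mod}$. Let $\kappa$ be an ample class on $\overline{\mathcal M}_g$. On the normalization of $\overline{\mathcal M}_{b,s+1}$ in $\mathcal T/\Gamma$, consider
$$D=\sum_{\sigma\in\mathrm{Mod}/\Gamma}(\phi\circ\sigma)^*\kappa.$$
This class is invariant, so it comes from $\mathrm{Pic}(\overline{\mathcal M}_{b,s+1})\otimes\mathbb Q$. That group is spanned by the Hodge class, the $\psi$-classes and the boundary classes [A-C]. Write
$$D=a\lambda+\sum_{z\in Z^+}a_z\psi_z-\sum_ca_c\delta_c,$$
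where $c$ runs over the topological types of curves.

Let $R$ be a component of the complement of a multicurve. Fix its underlying compact curve and let its punctures vary. On the resulting configuration space,
$$D\equiv\sum_{z\in R}a_z\psi_z+\sum_{c\subset\partial R}a_c\psi_c.\tag{5.2}$$

If $R$ has genus $2$ or $3$, has connected boundary and does not contain $x$, then the left side of (5.2) is $\equiv0$ by assumption. The $\psi$-classes are independent, so $a_{\partial R}=0$, and $a_z=0$ for $z\in R$. In particular $a_z=0$ for every $z\in Z$.

Next let $p$ be either the point $x$ or a curve enclosing only $x$ and one point $z\in Z$. Join $p$ to a block. We obtain a subsurface of genus $2$ whose two punctures are $p$ and a new curve $y$. No block moves $F$, for any of the maps $\phi\circ\sigma$. So Lemma 3.7 and (5.2) give $a_p=a_y$. Repeat with $y$ in place of $p$, until the side not containing $x$ has genus $2$ or $3$. We conclude that $a_p=0$.

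Now consider the curve $B\subset\overline{\mathcal M}_{b,s+1}$ traced out by $x$. The class $\lambda$ has degree zero on it. It meets only the boundary divisors on which $x$ collides with a point of $Z$. Hence $D\cdot B=0$. But every summand of $D$ has nonnegative degree, and $\phi^*\kappa$ has positive degree because $X$ is not isotrivial. This is a contradiction. ∎

### *§5.2 Simple curves with closed lifts*

We now prove Theorem 1.4. We embed an expander graph in the surface and count closed walks in its cover. Bounding degenerate closed walks by shorter closed walks is a method from extremal graph theory; see Janzer [J].

*Proof of Theorem 1.4.* After decreasing $c$, we may assume that $b$ is large. Fix a prime $p\equiv1\pmod4$ with $p>2^{20}$. Let $q\equiv1\pmod4$ be a large prime modulo which $p$ is not a square. By [L-P-S] there is a connected bipartite Cayley graph $\mathcal G$ of valence $p+1$ with the following properties:

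(a) it has $v=q(q^2-1)$ vertices;

(b) its girth $\ell$ is at least $4\log_pq-\log_p4$;

(c) the eigenvalues of its simple random walk, other than $\pm1$, have absolute value at most $\vartheta=2\sqrt p/(p+1)$.

Since $\vartheta\le p^{-0.45}$, we have $\vartheta^\ell\le2v^{-0.6}$. Since $\mathcal G$ is vertex transitive, the probability of return after $2r$ steps satisfies
$$p_{2r}\le2/v+\vartheta^{2r}.\tag{5.3}$$

By the prime number theorem for arithmetic progressions, we may choose $q$ so that $\mathcal G$ has at most $b$ edges and $v$ is at least a constant multiple of $b$. Thicken $\mathcal G$ to an oriented surface, and attach all of its boundary circles to one connected planar surface. The result has genus at most $b$. So $\mathcal G$ embeds in the given surface with connected complement, and every simple cycle of $\mathcal G$ is a nonseparating curve.

Let $\tilde{\mathcal G}\to\mathcal G$ be the induced cover, of degree $d$. Let $P$ be the symmetric transition matrix of the simple random walk on $\tilde{\mathcal G}$. For even $n$, the number of closed walks of length $n$ is $(p+1)^n\operatorname{tr}P^n$, and $\operatorname{tr}P^n\ge1$.

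For a vertex $u$ of $\mathcal G$, let $E_u$ be the orthogonal projection onto the functions supported over $u$. Consider the closed walks whose images in $\mathcal G$ coincide at two given times $i$ and $i+j$, where $j\le n/2$. Their proportion is
$$\beta_j=\frac1{\operatorname{tr}P^n}\sum_u\operatorname{tr}\bigl(E_uP^jE_uP^{n-j}\bigr).$$
We claim that
$$\beta_j\le p_{2r}\,(dv)^{2r/n}\qquad\text{whenever }2r\le j.\tag{5.4}$$

To see this, put $Q_u=P^rE_uP^r$. These matrices are positive semidefinite, and their sum is $P^{2r}$. Also
$$\|Q_u\|=\|E_uP^{2r}E_u\|\le p_{2r},$$
since the nonzero rows of the nonnegative symmetric matrix $E_uP^{2r}E_u$ have sum $p_{2r}$. Computing in an eigenbasis of $P$ and using the weighted inequality of the means, we obtain
$$\operatorname{tr}\bigl(Q_uP^{j-2r}Q_uP^{n-j-2r}\bigr)\le\operatorname{tr}\bigl(Q_u^2P^{n-4r}\bigr)\le p_{2r}\operatorname{tr}\bigl(Q_uP^{n-4r}\bigr).$$
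Summing over $u$ gives $\beta_j\operatorname{tr}P^n\le p_{2r}\operatorname{tr}P^{n-2r}$. By Hölder's inequality,
$$\operatorname{tr}P^{n-2r}\le(dv)^{2r/n}(\operatorname{tr}P^n)^{1-2r/n}\le(dv)^{2r/n}\operatorname{tr}P^n.$$
This proves (5.4).

Put $r_0=\lceil\log v\rceil$, and let $n$ be the least even integer with $n\ge2r_0\log(dv)$. Since $\ell=O(\log v)$, we have $n\ge4\ell+4$. Call a closed walk *bad* if its image in $\mathcal G$ is at the same vertex at two times whose cyclic distance is at least $\ell$.

Apply (5.3) and (5.4) with $r=\min(\lfloor j/2\rfloor,r_0)$. The proportion of bad walks is at most
$$e\,n\sum_{j=\ell}^{n/2}\Bigl(\frac3v+\vartheta^{j-1}\Bigr)=O\Bigl(\frac{n^2}v+\frac n{v^{0.6}}\Bigr).$$
If $\log d\le c\sqrt b/\log b$, then $n=O(c\sqrt v+\log^2v)$. For small $c$ and large $b$ the proportion is less than $1$. So there is a closed walk which is not bad.

Its image in $\mathcal G$ is not null-homotopic. Otherwise the image would lift to a closed walk in a tree. Choose a vertex of the tree such that each component of its complement contains at most $n/2$ of the $n$ positions of the walk. The walk visits this vertex, with gaps at most $n/2+1$. Two of the visits then have cyclic distance at least $n/4-1\ge\ell$, and the walk would be bad.

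Now delete backtracks cyclically. What remains is a nontrivial closed walk in $\mathcal G$ without backtracking, which still has a closed lift. If it repeated a vertex, both intervening segments would have length at least $\ell$, and the original walk would be bad. It is therefore a simple cycle, and the proof is complete. ∎

### *§5.3 Conclusion*

*Proof of Theorem 1.2.* Suppose that $g<\exp(c\sqrt b/\log b)$ with $c$ small. Since $g\ge2$, this forces $b$ to be large. By Propositions 4.7 and 2.1, all the sets $V(\cdot)$ are then empty.

Let $S$ be the subsurface of Proposition 5.1, and let $R$ be its complement. Then $x\in R$, and $R$ has genus at least $b-3$. By Lemma 3.6 (i), $R$ does not move $F$. Hence the group
$$G=\rho\bigl(\pi_1(R\setminus Z,x)\bigr)$$
is finite. A finite subgroup of $\mathrm{Mod}(F)$ acts on a Riemann surface of genus $g$ [Ker], so $|G|\le84(g-1)$ by the Hurwitz bound.

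The group $G$ is generated by the loops around the punctures in $R$ together with at most $\log_2|G|$ of the handles of $R$. The remaining handles form a subsurface $R_1$ of genus at least $b/2$. The loops in the complement of $R_1$ already have monodromy group $\rho(\pi)$.

Apply Theorem 1.4 to the regular $G$-cover of $R_1$. For small $c$ we obtain a nonseparating simple closed curve $\alpha\subset R_1$ with $\rho(\alpha)=1$.

Cut $\Sigma$ along $\alpha$ and cap off the two boundary circles with discs, obtaining a surface $\Sigma'$. Then $\rho$ factors through
$$\pi/\langle\!\langle\alpha\rangle\!\rangle=\pi'*\langle t\rangle,\qquad\pi'=\pi_1(\Sigma'\setminus Z,x),$$
and $\rho(\pi')=\rho(\pi)$. Dragging one of the discs along a loop $w\in\pi'$ defines a mapping class of $(\Sigma,Z^+)$. On this quotient it acts as the identity on $\pi'$ and sends $t$ to $tw$.

The orbit of $\rho$ therefore contains the homomorphisms $\rho_w$ given by
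$$\rho_w|_{\pi'}=\rho|_{\pi'},\qquad\rho_w(t)=\rho(t)\rho(w).$$
There are infinitely many of these, since $\rho(\pi)$ is infinite. An element conjugating one of them to another centralizes $\rho(\pi)$, and this centralizer is finite. So they lie in infinitely many conjugacy classes, contradicting Proposition 3.2. This proves Theorem 1.2. ∎
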